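\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
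\newcommand{\cS}{\mathcal{S}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cInd}{cInd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}

\title{Exotic Monoidal Structures and Abstract Automorphicity in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Dor used the Weil representation to define a symmetric monoidal structure on the smooth representations of $\GL(2)$, with the Whittaker space as its unit. We extend this structure to $\GL(n)$, for all $n$ and over every non-Archimedean local field. Distinct irreducible representations have product zero, and the square of an irreducible representation is its standard module.

Over a function field, the Poincar\'e series for $\GL(n)$ become a commutative algebra, whose irreducible modules are exactly the irreducible automorphic representations. Among split groups with connected center, a local structure of this kind, linear over the Bernstein center, exists precisely in type $A$.
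\end{abstract}

\tableofcontents

\section{Introduction}

All local fields in this paper are non-Archimedean, and all global fields are function fields. The characteristic is arbitrary. Representations are smooth and complex.

In \cite{Dor20}, Dor found an unexpected tensor product on the representations of $\GL(2)$, in characteristic $\neq 2$. He used it to turn a space of automorphic functions into a commutative algebra, and called its modules \emph{abstractly automorphic}. The irreducible modules were determined in \cite{Dor21}. The introduction of \cite{Dor20} asks for a generalization to other groups, and singles out $\GL(n)$ as the case in which these modules might still form a full subcategory of all representations. We are not aware of an earlier construction for any $n\geq 3$.

We give one for all $n$. Part~\ref{part:local} treats the local theory, which contains the main difficulty. Part~\ref{part:global} deduces the global theory from it.

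\subsection{Symmetric Monoidal Structure}

Let $F$ be a local field and $G=\GL_n(F)$. Let $U\subseteq G$ be the upper triangular unipotent subgroup, and put $\theta(u)=\psi(\sum u_{i,i+1})$ for a non-trivial additive character $\psi$. The \emph{Whittaker space} is $\one=\cInd_U^G\theta$. For a left module $M$, we write $M^T$ for the right module obtained by transposition. We put $\Phi(M)=\one^T\otimes_G M$. This is isomorphic to the exact functor of $\theta$-co-invariants.

\begin{theorem}\label{thm:intro_local}
The category $\Mod(G)$ has a canonical symmetric monoidal structure $\star$ with unit $\one$, which preserves colimits in each variable and is bilinear over the Bernstein center. It has the following properties.
\begin{enumerate}
\item There is a natural isomorphism $\Phi(M\star N)\cong M^T\otimes_G N$.
\item If $\pi\not\cong\pi'$ are irreducible, then $\pi\star\pi'=0$. The square $\pi\star\pi$ is the standard module with Langlands quotient $\pi$.
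\item For $n\geq2$, there is a natural isomorphism $S(\M_n(F))\otimes_G M\cong\cL\star M$, where $\cL$ is the induced module underlying the Hecke integrals for $\GL(n)\times\GL(1)$.
\item For $n=2$ and $\operatorname{char}F\neq2$, it is the structure of \cite{Dor20}.
\end{enumerate}
\end{theorem}

Here $S(X)$ denotes the locally constant compactly supported functions on $X$. Property~1 says that $\Mod(G)$ is a commutative Frobenius algebra, as in \cite[\S3.6]{Dor20}.

A product on $\Mod(G)$ is given by a $G^3$-module, which for $n=2$ comes from the Weil representation. We build this module out of $\one$ alone. Over the Bernstein center, $\one$ is a lattice in its generic fiber, and is contained in a second natural lattice. Our $G^3$-module consists of the bilinear operations on the generic fiber that respect this pair of lattices. The coherence axioms are then automatic. What needs proof is that the ternary operations are the tensor product of two copies of the binary ones. We show this by filtering the operations by tensor powers of families of standard modules.

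Several ingredients come from elsewhere. The filtration adapts the Gordon filtration of Feigin--Odesskii shuffle algebras \cite{FHHSY09}. For unary operations, it gives a form of the affine cellular structure of the affine Hecke algebra \cite{KX12}, and our description of that algebra is akin to the one in \cite{GKV97}. The dimension count in Claim~\ref{claim:delta} follows the recursion of Garsia and Procesi \cite{GP92}. The view of $\one$ as a family over the Bernstein center is taken from \cite{BH03,Hel16}.

\subsection{Abstractly Automorphic Representations}

Now let $F$ be a global function field with adeles $\bA$, and let $\psi$ be a non-trivial character of $\bA/F$. Put $\cS=S(\GL_n(F)\backslash\GL_n(\bA))$. Let $\cI\subseteq\cS$ be the space of Poincar\'e series, that is, the image of the map
\begin{equation}\label{eq:poincare}
\one=\cInd_{U(\bA)}^{\GL_n(\bA)}\theta\longrightarrow\cS,\qquad w\longmapsto\sum_{\gamma\in U(F)\backslash\GL_n(F)}w(\gamma g).
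\end{equation}

\begin{theorem}\label{thm:intro_global}
The local products define a symmetric monoidal structure on $\Mod(\GL_n(\bA))$, for which $\cI$ is a unital commutative algebra. The $\cI$-modules form a full subcategory $\Mod^{\mathrm{aut}}(\GL_n(\bA))$, with the following properties.
\begin{enumerate}
\item It is closed under subquotients, direct sums and contragredients.
\item It contains $\cS$, and the space $\widetilde{\cS}$ of all smooth functions on $\GL_n(F)\backslash\GL_n(\bA)$.
\item Its irreducible objects are exactly the irreducible subquotients of the space of automorphic forms.
\end{enumerate}
\end{theorem}

For $n=2$, this is the algebra of \cite[\S4.5]{Dor20}, since a surjective unit determines the multiplication.

\subsection{Additional Consequences}

Appendix~\ref{app:other} determines how far the local statement can be taken.

\begin{theorem}\label{thm:intro_other}
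Let $\mathbf G$ be a split connected reductive group over a local field $F$, whose center is a torus. The following are equivalent.
\begin{enumerate}
\item The category $\Mod(\mathbf G(F))$ has a colimit preserving symmetric monoidal structure, bilinear over the Bernstein center, whose unit is the Whittaker space.
\item Every simple factor of $\mathbf G$ has type $A$.
\end{enumerate}
\end{theorem}

\begin{remark}
For other groups, one may still hope for a product that mixes the Bernstein blocks meeting an $L$-packet. We do not settle that question, and we do not treat Archimedean places. We also do not extend the multiplication $\cI\star\cS\to\cS$ to a map $\cS\star\cS\to\widetilde\cS$, which theta series provide when $n=2$.
\end{remark}

\part{Symmetric Monoidal Structure}\label{part:local}

\section{A Product on Modules of \texorpdfstring{$\GL(n)$}{GL(n)}}\label{sect:product}

\subsection{Introduction}

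Let $F$ be local and $G=\GL_n(F)$. Fix a Haar measure, so that $S(G)$ is an algebra. A module $M$ is \emph{degenerate} if $\Phi(M)=0$, or equivalently if it has no generic irreducible subquotient.

\begin{recollection}\label{rec:known}
We use the following known results.
\begin{enumerate}
\item For irreducible $\pi$, the right module $\pi^T$ is the smooth dual of $\pi$. Hence transposition fixes the Bernstein center pointwise. The flip of the two factors acts trivially on $\one^T\otimes_G\one$. See \cite{GK75}.

\item Let $\fs$ be a Bernstein block, whose cuspidal supports consist of $m_i$ unramified twists of $\rho_i$, for inertially inequivalent cuspidal $\rho_1,\dots,\rho_r$. There is an idempotent $\varepsilon\in S(G)_\fs$ such that $M\mapsto\varepsilon M$ identifies the block with the modules over
\[
H=\varepsilon S(G)\varepsilon\cong H_{m_1}(q_1)\otimes\dots\otimes H_{m_r}(q_r),\qquad q_i>1,
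\]
where $H_m(q)$ is the affine Hecke algebra of $\GL(m)$. The center consists of the Laurent polynomials symmetric in each of $r$ sets of variables. Twisting a cuspidal factor by $|\det|$ multiplies its variable by $q_i^{\pm1}$. See \cite{BK93,BK99}.

\item This equivalence takes $\one_\fs$ to $He$, where $e$ is the sign idempotent of the finite Hecke algebra. This is due to Chan and Savin \cite[Theorem~1.1]{CS19}; see \cite[Theorem~4.2]{Cha21} for the statement for all blocks. Thus the degenerate modules are those killed by $e$.

\item Irreducible representations correspond to multisets of segments. Each $\pi$ is the unique irreducible quotient of a standard module $M(\pi)$, induced from the essentially square-integrable representations attached to its segments. We have $\dim\Phi(M(\pi))=1$, and $M(\pi)=\pi$ if no two segments are linked \cite{Rod73,Zel80}. The module $M(\pi)$ has no non-zero degenerate submodule \cite{JS83}.
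\end{enumerate}
\end{recollection}

\subsubsection{Statement of the Main Result}

Fix a block $\fs$. Let $Z$ be its center, and $K$ the fraction field of $Z$. Put
\[
W=\one_\fs,\qquad V=W\otimes_Z K.
\]
Let $E$ be the largest submodule of $V$ that contains $W$ and has $E/W$ degenerate.

\begin{construction}\label{const:Y}
For $k\geq0$, let $Y_\fs(k)$ be the space of $K$-multilinear maps $y\colon V^k\to V$ that are fixed by an open subgroup of $G^{k+1}$ and satisfy
\[
y(W,\dots,W)\subseteq W,\qquad y(W,\dots,W,E,W,\dots,W)\subseteq E,
\]
the second condition being imposed for each position of $E$. Put $Y(k)=\bigoplus_\fs Y_\fs(k)$. This space has a left action of $G$ on the output, and $k$ right actions on the inputs. Note that $Y(0)=\one$. Define
\[
M\star N=Y(2)\otimes_{G\times G}(M\otimes N).
\]
\end{construction}

The two conditions are preserved when one operation is substituted into another.

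\begin{theorem}\label{thm:gluing}
\leavevmode
\begin{enumerate}
\item The action map $S(G)\to Y(1)$ is an isomorphism.
\item For $k\geq1$ and $l\geq0$, substitution into any one input is an isomorphism
\[
Y(k)\otimes_G Y(l)\xrightarrow{\sim}Y(k+l-1).
\]
\item After transposing the right actions, the action of $\fS_k\ltimes G^{k+1}$ on $Y(k)$ extends to an action of $\fS_{k+1}\ltimes G^{k+1}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:monoidal}
The functor $\star$ is a colimit preserving symmetric monoidal structure on $\Mod(G)$ with unit $\one$. It is bilinear over the Bernstein center, and $\Phi(M\star N)\cong M^T\otimes_G N$.
\end{corollary}
\begin{proof}
Item~2 identifies every bracketing of a $k$-fold product with $Y(k)\otimes_{G^k}(M_1\otimes\dots\otimes M_k)$. This gives the associator. The unit constraint is $Y(2)\otimes_G Y(0)\cong Y(1)\cong S(G)$, and the symmetry exchanges the inputs. The coherence diagrams commute because substitution of multilinear maps is associative and compatible with permutations. Bilinearity and preservation of colimits hold by construction. By Item~3, applying $\Phi$ to the output of $Y(2)$ has the same effect as substituting $\one$ into an input, so it gives $S(G)$.
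\end{proof}

We prove Theorem~\ref{thm:gluing} one block at a time. Subsection~\ref{subsect:hecke} translates it into a statement about Laurent polynomials. Subsection~\ref{subsect:strings} introduces the filtration, and Subsection~\ref{subsect:proof} contains the proof.

\subsection{Passage to the Affine Hecke Algebra}\label{subsect:hecke}

Applying $\varepsilon$ to all $k+1$ actions turns $Y_\fs(k)$ into the space defined in the same way from the $H$-modules corresponding to $W\subseteq E\subseteq V$. It therefore suffices to prove Items~1 and~2 for $H$. We keep the same letters for these modules.

We write the argument for one factor $H=H_m(q)$. With several factors, $\fS_m$ becomes a product of symmetric groups, partitions become tuples of partitions, and products over pairs of indices run over pairs in the same factor. Claim~\ref{claim:delta} then follows by taking tensor products, and the other proofs are unchanged.

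Put $A=\CC[x_1^{\pm1},\dots,x_m^{\pm1}]$. It is free of rank $m!$ over $Z=A^{\fS_m}$. The algebra $H$ acts faithfully on $A$, and is generated by $A$ and the operators
\[
T_if=qf-(x_i-qx_{i+1})\frac{f-s_if}{x_i-x_{i+1}}.
\]
Comparing ranks gives $H\otimes_Z K=\End_K(A\otimes_Z K)$. Let
\[
\delta=\prod_{i<j}(x_i-qx_j),\qquad D=\prod_{i<j}(x_i-x_j).
\]
Since $\delta/(x_i-qx_{i+1})$ is $s_i$-invariant, we have $T_i(\delta f)=-\delta f$ if and only if $s_if=f$. We may thus identify $W=He$ with $\delta A$, and $V$ with $A\otimes_Z K$. Then $eW=Z\delta$.

Define a symmetric form on $V$ by
\begin{equation}\label{eq:form}
\langle f,g\rangle=\sum_{w\in\fS_m}w\Big(\frac{fg}{\delta D}\Big).
\end{equation}
The classical pairing $\sum_w w(fg/D)$ is perfect on $A$ over $Z$, so $W$ and $A$ are dual lattices for \eqref{eq:form}. The operators $x_j$ are self-adjoint. So are the $T_i$, again by the invariance of $\delta/(x_i-qx_{i+1})$. We use the resulting anti-involution to identify left and right $H$-modules.

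The element $\langle\delta,\delta\rangle$ is a polynomial of degree zero. It is non-zero, because the form is non-degenerate on $eV=K\delta$. Hence
\[
E=\{v: eHv\subseteq Z\delta\}=\{v:\langle v,H\delta\rangle\subseteq Z\}=A.
\]
Since $W$ and $E$ are dual, the space of $(k-1)$-ary operations becomes
\begin{equation}\label{eq:intersection}
Y_k=\bigcap_{a=1}^k E^{\otimes(a-1)}\otimes W\otimes E^{\otimes(k-a)}\ \subseteq\ E^{\otimes k},
\end{equation}
with tensor products over $Z$. Substitution becomes contraction by the form. We have $H\subseteq Y_2$. We must show that this is an equality, and that contraction
\begin{equation}\label{eq:contraction}
Y_k\otimes_H Y_l\longrightarrow Y_{k+l-2}\qquad(k\geq2,\ l\geq1)
\end{equation}
is bijective.

\begin{proof}[Proof of Item~3 of Theorem~\ref{thm:gluing}]
We return to $G$-modules for this proof. By the above, $W$ is finitely generated and projective, and its invariants under each compact open subgroup are finite projective over $Z$. Thus $\Phi(W)=W^T\otimes_G W$ is a projective $Z$-module of rank one. It is free, as $Z$ is factorial. A generator gives a non-degenerate form on $V$ with $(gv,w)=(v,g^Tw)$. It is symmetric by Recollection~\ref{rec:known}(1).

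For $W\subseteq N\subseteq V$, the quotient $N/W$ is degenerate exactly when $\Phi(N)=\Phi(W)$, that is, when $(W,N)\subseteq Z$. So $W$ and $E$ are dual for this form too. Consequently, formula \eqref{eq:intersection}, read for $G$-modules, describes $Y_\fs(k-1)$. It is stable under $\fS_k$.
\end{proof}

\subsection{Restriction to Strings}\label{subsect:strings}

Let $\la$ be a partition of $m$, with row lengths $\la_a$ and column lengths $\la'_j$. Give the box in row $a$ and column $j$ the \emph{value} $q^{j-1}z_a$, where the $z_a$ are variables. Let $R_\la$ be the ring of Laurent polynomials in the $z_a$ that are invariant under permutations of rows of equal length. Substituting the $m$ values defines a finite map $Z\to R_\la$. We write $y|_\la$ for the image of $y\in A^{\otimes k}$ in $A^{\otimes k}\otimes_Z R_\la$. Note that $R_{(1^m)}=Z$.

A \emph{numbering} of $\la$ is a bijection $\sigma$ from $\{1,\dots,m\}$ to the boxes. Let $f(\sigma)$ be the result of replacing each $x_i$ in $f$ by the value of $\sigma(i)$. The boxes have distinct values, so an element of $A^{\otimes k}\otimes_Z R_\la$ is determined by evaluating it on $k$-tuples of numberings. We have $\delta(\sigma)\neq0$ exactly when $\sigma$ is \emph{increasing}, meaning that the numbers increase along each row. There are $d_\la=m!/\prod_a\la_a!$ increasing numberings.

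\begin{construction}
Let $\Delta_\la\subseteq A\otimes_Z R_\la$ consist of the elements that vanish at every numbering which is not increasing. This is the saturation over $R_\la$ of the image of $W\otimes_Z R_\la$. Hence it is an $H$-submodule, of rank $d_\la$ over $R_\la$.

Fix a total order on partitions that refines the dominance order. Filter $Y_k$ by
\[
\cF_\la Y_k=\{y\in Y_k: y|_\mu=0\text{ for all }\mu>\la\}.
\]
We identify the graded piece $\gr_\la Y_k$ with the image of $\cF_\la Y_k$ under $y\mapsto y|_\la$.
\end{construction}

We will need explicit elements of these modules. Cut $\{1,\dots,m\}$ into consecutive intervals $X_1,X_2,\dots$ of sizes $\la'_1,\la'_2,\dots$. Let $\fS^\la$ be the corresponding Young subgroup, and $A^\la$ its ring of invariants. Let $e_\la\in H$ be the idempotent of the character $T_i\mapsto q$ of its finite Hecke algebra. Then $e_\la$ is self-adjoint, and $e_\la A=A^\la$.

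Write $i\prec j$ if $i$ lies in an earlier interval than $j$, and $i\sim j$ if $i\neq j$ lie in the same interval. Define two elements of $A^\la$ by products over ordered pairs:
\[
D_\la=\prod_{i\prec j}(x_i-x_j),\qquad c_\la=\prod_{i\prec j\text{ or }i\sim j}(x_i-qx_j).
\]

Call a numbering $\sigma$ of a partition $\mu$ \emph{$\la$-strict} if $i\prec j$ whenever $\sigma(j)$ is immediately to the right of $\sigma(i)$. This is equivalent to $c_\la(\sigma)\neq0$, and also to the whole $\fS^\la$-orbit of $\sigma$ being increasing. Such a numbering sends $X_1\cup\dots\cup X_j$ into the first $j$ columns. So it exists only if $\mu\leq\la$.

For $\mu=\la$, the $\la$-strict numberings are those sending each $X_j$ onto column $j$. They form one $\fS^\la$-orbit. Evaluation on this orbit is a map
\[
\ev_\la\colon A^\la\to R_\la.
\]
It is onto, because it takes $\sum_{i\in X_j}x_i^p$ to a non-zero multiple of $\sum_{\la_a\geq j}z_a^p$ for every $p\in\mathbb Z$.

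\begin{construction}
Let $\sigma_\la$ be a $\la$-strict numbering of $\la$. With superscripts denoting tensor factors, put
\begin{align*}
v_\la&=\prod_{i\prec j}\big(x_i-x_j(\sigma_\la)\big)\ \in\ A^\la\otimes_Z R_\la,\\
y_{k,\la}&=c_\la^{(1)}\prod_{a=2}^k\prod_{i\prec j}\big(x_i^{(a)}-x_j^{(1)}\big)\ \in\ (A^\la)^{\otimes k}.
\end{align*}
\end{construction}

The element $v_\la$ equals $\ev_\la(D_\la)$ on the orbit of $\sigma_\la$, and vanishes elsewhere. In particular, $v_\la\in\Delta_\la$. Likewise, for numberings of any partition,
\begin{equation}\label{eq:values}
y_{k,\la}(\sigma_1,\dots,\sigma_k)=
\begin{cases}
(c_\la D_\la^{k-1})(\sigma_1)&\text{if all $\sigma_a$ lie in one $\fS^\la$-orbit},\\
0&\text{otherwise}.
\end{cases}
\end{equation}
Taking the partition $(1^m)$ shows that $y_{k,\la}$ is $\fS_k$-invariant. As $\delta$ divides $c_\la$, it lies in $Y_k$. Equation~\eqref{eq:values} then gives
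\begin{equation}\label{eq:leading}
y_{k,\la}\in\cF_\la Y_k,\qquad y_{k,\la}|_\la=\epsilon_\la v_\la^{\otimes k},\qquad\text{where }\epsilon_\la=\frac{\ev_\la(c_\la)}{\ev_\la(D_\la)}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:gluing}}\label{subsect:proof}

The theorem rests on three claims, which we prove after deducing it. Tensor powers of $\Delta_\la$ are taken over $R_\la$.

\begin{claim}\label{claim:delta}
\leavevmode
\begin{enumerate}
\item We have $e_\la\Delta_\mu=0$ for $\mu>\la$, and $e_\la\Delta_\la=R_\la v_\la=A^\la v_\la$.
\item We have $\Delta_\la=Hv_\la$, and this is a direct summand of $A\otimes_Z R_\la$ over $R_\la$.
\end{enumerate}
\end{claim}

\begin{claim}\label{claim:graded}
For $k\geq1$, we have $\gr_\la Y_k=\epsilon_\la\Delta_\la^{\otimes k}$. The $H^{\otimes k}$-module $\cF_\la Y_k$ is generated by the $y_{k,\mu}$ with $\mu\leq\la$.
\end{claim}

\begin{claim}\label{claim:orthogonal}
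We have $\Delta_\mu\otimes_H\Delta_\la=0$ for $\mu\neq\la$. The two actions of $R_\la$ on $\Delta_\la\otimes_H\Delta_\la$ agree, and this module is cyclic. For $k\geq 1$ and any $R_\la$-module $N$, there is an $H^{\otimes(k-1)}$-linear surjection
\[
\Delta_\la^{\otimes(k-1)}\otimes_{R_\la}N\twoheadrightarrow Y_k\otimes_H(\Delta_\la\otimes_{R_\la}N).
\]
\end{claim}

\begin{example}
Let $m=2$. Then $\Delta_{(1,1)}=E$, and $\Delta_{(2)}$ is the family of twisted Steinberg modules. Put $f=(x_1-qx_2)(x_2-qx_1)$. Claim~\ref{claim:graded} says that $Y_k$ contains $fE^{\otimes k}$, with quotient $\Delta_{(2)}^{\otimes k}$.
\end{example}

\begin{proof}[Proof of Items~1 and~2 of Theorem~\ref{thm:gluing}]
For $f,g\in A^\la$, sum first over $\fS^\la$ in \eqref{eq:form}. This gives
\[
\langle f,g\rangle=\kappa_\la\sum_{w\in\fS_m/\fS^\la}w\Big(\frac{fg}{c_\la D_\la}\Big),\qquad
\kappa_\la=\sum_{u\in\fS^\la}u\Big(\frac{c_\la/\delta}{D/D_\la}\Big).
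\]
Here $\kappa_\la$ is a polynomial of degree zero. It is non-zero, since the form is non-degenerate on $e_\la V$. Together with \eqref{eq:values}, this shows that the operator $y_{2,\la}$ equals $\kappa_\la e_\la$. So $Y_2=H$ by Claim~\ref{claim:graded}.

The same formulas show that $y_{k,\la}\otimes y_{l,\la}$ contracts to $\kappa_\la y_{k+l-2,\la}$. An element of $Y_k$ lies in $E^{\otimes(k-1)}\otimes W$, so contraction with it is a $Z$-linear map $A^{\otimes l}\to A^{\otimes(k+l-2)}$. It therefore commutes with every restriction $|_\mu$, and preserves the filtrations. By Claims~\ref{claim:graded} and~\ref{claim:orthogonal}, we obtain surjections
\[
\Delta_\la^{\otimes(k+l-2)}\twoheadrightarrow Y_k\otimes_H\gr_\la Y_l\twoheadrightarrow\gr_\la Y_{k+l-2}\cong\Delta_\la^{\otimes(k+l-2)}.
\]
A surjective endomorphism of a finite $Z$-module is bijective, so both maps are isomorphisms. By right exactness and induction on $\la$, each map $Y_k\otimes_H\cF_\la Y_l\to\cF_\la Y_{k+l-2}$ is an isomorphism. For the largest $\la$, this is \eqref{eq:contraction}.
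\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:delta}]
An element $f\in e_\la\Delta_\mu$ is $\fS^\la$-invariant, so it is supported on the $\la$-strict numberings. Thus $f=0$ if $\mu>\la$. If $\mu=\la$, then $f=rv_\la$ with $r$ in the fraction field of $R_\la$. The functional
\[
g\mapsto\sum_{w\in\fS_m/\fS^\la}w(g/D_\la)
\]
maps $A^\la$ to $Z$, and its base change sends $v_\la$ to $1$. Hence $r\in R_\la$. Finally, $gv_\la=\ev_\la(g)v_\la$ for $g\in A^\la$, and $\ev_\la$ is onto. This proves Item~1.

For Item~2, we degenerate to $z=0$. Let $A^+,Z^+,R^+$ be the subrings of polynomials in $A,Z,R_\la$. Let $H^+_m$ be the algebra generated by $A^+$ and the $T_i$. The $T_i$ preserve degrees and $v_\la$ is homogeneous, so
\[
X=(A^+\otimes_{Z^+}R^+)\big/H^+_mR^+v_\la
\]
is a finite graded $R^+$-module. Its rank is at least $m!-d_\la$, because $v_\la\in\Delta_\la$. We will show that its fiber at $0$ has dimension at most $m!-d_\la$. The graded Nakayama lemma then makes $X$ free of this rank. After inverting $\prod z_a$, we find that $HR_\la v_\la=Hv_\la$ is a direct summand of rank $d_\la$. It lies in $\Delta_\la$, which has the same rank, so the two are equal.

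Let $C_m=A^+\otimes_{Z^+}\CC$ be the co-invariant algebra. For a composition $\alpha$ of $m$, with consecutive intervals $X_j$ of sizes $\alpha_j$, put
\[
u_\alpha=\prod_j\prod_{i\in X_j}x_i^{\alpha_{j+1}+\alpha_{j+2}+\cdots}\in C_m,\qquad N_\alpha=H_m^+u_\alpha.
\]
The fiber of $X$ at $0$ is $C_m/N_{\la'}$. So we must prove that $\dim N_{\la'}\geq d_\la$.

First, $N_\alpha$ does not depend on the order of the parts of $\alpha$. Indeed, the invariants of the Young subgroup $\fS_\alpha$ in $C_m$ form the cohomology ring of a partial flag variety. Its top degree is $\sum_{j<j'}\alpha_j\alpha_{j'}$, and it is one-dimensional in this degree. The monomial $u_\alpha$ spans this line, since it belongs to the basis of $C_m$ in which the exponent of $x_i$ is at most $m-i$. If $\beta$ is a rearrangement of $\alpha$, then the finite Hecke algebras of $\fS_\alpha$ and $\fS_\beta$ are conjugate by $T_w$, where $w$ is the block permutation. This conjugation takes generators to generators. As $T_w$ is invertible and preserves degrees, $T_wu_\alpha$ is a non-zero multiple of $u_\beta$.

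We now use induction on $m$. For $0\leq p<m$, we have $x_1^pC_m/x_1^{p+1}C_m\cong C_{m-1}$, as a module for $H_{m-1}^+$ in the variables $x_2,\dots,x_m$. Fix a row $a$ of $\la$. Let $\la^{(a)}$ be the partition obtained by decreasing the part $\la_a$ by one. Let $h\geq a$ be the height of column number $\la_a$, and rearrange $\la'$ into a composition $\beta=(h,\beta_2,\dots)$. Then $\beta^-=(h-1,\beta_2,\dots)$ is a rearrangement of the columns of $\la^{(a)}$, and
\[
x_1^{m-a}\,u_{\beta^-}(x_2,\dots,x_m)=x_1^{h-a}u_\beta\in N_{\la'}.
\]
So the graded piece of $N_{\la'}$ with $p=m-a$ contains $N_{\beta^-}$. Summing over the rows gives
\[
\dim N_{\la'}\geq\sum_a d_{\la^{(a)}}=\sum_a\frac{\la_a}{m}\,d_\la=d_\la.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:graded}]
We first compute $\epsilon_\la$. Pairs of boxes in the same row contribute units. Fix distinct rows $a,b$, and a column $j\leq\min(\la_a,\la_b)$. The box $(a,j)$ and the row $b$ contribute the factors $q^{j-1}z_a-q^tz_b$, with $j\leq t\leq\la_b$ in the numerator and $j\leq t<\la_b$ in the denominator. Up to a unit, we therefore have
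\begin{equation}\label{eq:epsilon}
\epsilon_\la=\prod_{a\neq b}\ \prod_{j=1}^{\min(\la_a,\la_b)}\big(z_a-q^{\la_b-j+1}z_b\big).
\end{equation}
The exponents of $q$ are positive, so no two factors are proportional.

On the zero set of the factor indexed by $(a,b,j)$, the values in rows $a$ and $b$ can be regrouped into two strings, of lengths $\la_a+\la_b-j+1$ and $j-1$. The resulting partition $\mu$ strictly dominates $\la$. Hence, if $f\in Z$ has $f|_\mu=0$ for all $\mu>\la$, then $f|_\la\in\epsilon_\la R_\la$.

Let $y\in\cF_\la Y_k$. Expanding it in a $Z$-basis of $A^{\otimes k}$ gives $y|_\la=\epsilon_\la y'$, with $y'\in A^{\otimes k}\otimes_Z R_\la$. Since $y$ is divisible by $\delta$ in each factor, $y'$ vanishes unless all $k$ numberings are increasing. So a non-zero $R_\la$-multiple of $y'$ lies in $\Delta_\la^{\otimes k}$. This module is a direct summand by Claim~\ref{claim:delta}, and hence contains $y'$.

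Conversely, \eqref{eq:leading} and Claim~\ref{claim:delta} show that $H^{\otimes k}y_{k,\la}$ restricts onto $\epsilon_\la\Delta_\la^{\otimes k}$. This proves the first assertion. The second follows by induction on $\la$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:orthogonal}]
The module $\Delta_\mu$ is generated by $v_\mu=e_\mu v_\mu$. So $\Delta_\mu\otimes_H\Delta_\la$ is spanned by $v_\mu\otimes e_\mu\Delta_\la$. This vanishes for $\mu<\la$, and the case $\mu>\la$ is symmetric. For $\mu=\la$, it is $v_\la\otimes R_\la v_\la$. Each $r\in R_\la$ acts on $v_\la$ as some self-adjoint element of $A^\la$ does. Hence $rv_\la\otimes v_\la=v_\la\otimes rv_\la$.

Put $N'=\Delta_\la\otimes_{R_\la}N$. By Claim~\ref{claim:graded}, $\gr_\mu Y_k\otimes_H N'$ vanishes for $\mu\neq\la$. For $\mu=\la$, it is a quotient of $\Delta_\la^{\otimes(k-1)}\otimes_{R_\la}N$. By right exactness, $\cF_\la Y_k\otimes_H N'$ is isomorphic to $\gr_\la Y_k\otimes_H N'$, and maps onto $Y_k\otimes_H N'$.
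\end{proof}

\section{Standard Modules and Zeta Integrals}

\subsection{Introduction}

In this section we prove Properties~2, 3 and~4 of Theorem~\ref{thm:intro_local}, in that order. We continue to work in one block. By Recollection~\ref{rec:known}, a point $z\in\Spec R_\la$ is a multiset of segments of lengths $\la_a$. It thus determines an irreducible representation $\pi_z$, and every irreducible representation in the block comes from a unique pair $(\la,z)$.

\subsection{Products of Irreducible Representations}

\begin{proposition}\label{prop:fibers}
The fiber $\Delta_\la(z)$ of $\Delta_\la$ at $z$ is the standard module $M(\pi_z)$.
\end{proposition}
\begin{proof}
Twist the segments of $M(\pi_z)$ by independent unramified characters, and localize at the trivial twist. This gives a local domain $B$ over $R_\la$, and an $H\otimes_Z B$-module $I$ that is finite free over $B$. Its special fiber is $M(\pi_z)$, its generic fiber is irreducible, and $eI$ has rank one.

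A trivialization of $eI$ gives an $H$-linear map
\[
I\to\Hom_Z(eH,B)=E\otimes_Z B,
\]
which is bijective after applying $e$. Its kernel on the special fiber is a degenerate submodule of $M(\pi_z)$, and so vanishes. Therefore $I$ is a direct summand of $E\otimes_Z B$ over $B$. Its generic fiber is irreducible and contains $\delta$, so it is the generic fiber of $\Delta_\la\otimes_{R_\la}B$. Two direct summands with the same generic fiber are equal.
\end{proof}

\begin{theorem}\label{thm:squares}
For irreducible $\pi\not\cong\pi'$, we have $\pi\star\pi'=0$ and $\pi\star\pi\cong M(\pi)$.
\end{theorem}
\begin{proof}
Put $M=M(\pi)$ and $M'=M(\pi')$. By Proposition~\ref{prop:fibers} and Claim~\ref{claim:orthogonal}, $Y_3\otimes_H M$ is a quotient of $M\otimes_\CC M$. So $\pi\star\pi'$ is a quotient of $M\otimes_\CC(M\otimes_H M')$. The same claim shows that $M\otimes_H M'=0$ and $\dim M\otimes_H M\leq1$.

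It follows that $\pi\star\pi'=0$, and that $\pi\star\pi=M/N$ for some $N$. Now $\Phi(\pi\star\pi)=\pi^T\otimes_G\pi$ is non-zero, while $\dim\Phi(M)=1$. So $N$ is degenerate, and hence $N=0$.
\end{proof}

\subsection{Godement--Jacquet Vs.\ Hecke}

Let $n\geq2$. Let $Q\subseteq G$ be the group of upper triangular matrices with diagonal $(1,\dots,1,a)$ and with zero in position $(n-1,n)$. The Hecke integrals
\[
\int_{F^\times}w(\operatorname{diag}(1,\dots,1,a))\,|a|^s\,d^\times a
\]
of Whittaker functions $w$ transform under $Q$ by $\theta|_{Q\cap U}$ times a power of $|a|$.

\begin{theorem}\label{thm:GJ}
Put $\cL=S(\M_n(F))\otimes_G\one$. Then $\cL\cong\cInd_Q^G\chi$ for a character $\chi$ of this form, and there is a natural isomorphism
\[
\cL\star M\cong S(\M_n(F))\otimes_G M.
\]
\end{theorem}

Together with Corollary~\ref{cor:monoidal} and Theorem~\ref{thm:squares}, this gives
\[
\pi^T\otimes_G S(\M_n(F))\otimes_G\pi\cong\Phi(\pi\star\cL\star\pi)\cong\cL^T\otimes_G M(\pi)
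\]
for every irreducible $\pi$. For $n=2$ and generic $\pi$, such a comparison of the two kinds of test data is the subject of \cite[\S2]{Dor20}. The proof below describes $S(\M_n(F))$ spectrally. Closely related descriptions of Schwartz spaces appear in \cite{HY26}.

\begin{proof}
\emph{Step 1: the module $\cL$.} It is the space of twisted co-invariants of $S(\M_n(F))$ under column operations by $U$. If the first $n-1$ columns $c_1,\dots,c_{n-1}$ of a matrix are dependent, then $\theta$ is non-trivial on its stabilizer. So we may restrict to the open set where they are independent.

Apply the Fourier transform in the last column, with dual variable $\xi$. Taking co-invariants under the last column of $U$ now restricts functions to the locus
\[
\xi(c_1)=\dots=\xi(c_{n-2})=0,\qquad\xi(c_{n-1})=1,
\]
for a suitable sign in the transform. The group $G$ is transitive on this locus. The stabilizer of the standard point consists of the elements of $Q$ whose first $n-1$ columns are standard. The remaining part of $U$ acts by right translations, and taking its co-invariants gives $\cInd_Q^G\chi$.

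\emph{Step 2: denominators.} Write the restriction of $f\in S(\M_n(F))$ to $G$ as a series $\sum_{d\gg-\infty}f_d$, with $f_d\in S(G)$ supported where $\val\det=d$. The blocks and their centers are graded by $d$. For irreducible $\pi$, put $\pi_t=\pi\otimes t^{\val\det}$ and $L(\pi)=L(\frac{1-n}2,\pi)$.

We use the following facts from \cite{GJ72} and \cite[\S3]{Jac79}. The matrix coefficients of the series $\pi_t(f)=\sum t^d\pi(f_d)$ span $L(\pi_t)\CC[t^{\pm1}]$ as $f$ varies. Moreover, $L(s,\pi)$ is the product of the $L$-factors of one endpoint of each segment of $\pi$.

Thus $z\mapsto L(\pi_z)$ is a rational function $L_\la$ on $\Spec R_\la$. The element $P=L_{(1^m)}^{-1}$ lies in $Z$, and its term of lowest degree is $1$. The element $L_\la^{-1}\in R_\la$ divides $P|_\la$. The latter is a product of factors in one variable each, so it is prime to $\epsilon_\la$ by \eqref{eq:epsilon}.

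Let $\mathcal B=S(\M_n(F))_\fs$ and $f\in\mathcal B$. For each $d_0$, consider the points of $\Spec Z$ at which all $(Pf)_d$ with $d\geq d_0$ kill the fiber of $E$. These sets are closed, and they cover the dense open set where the fiber is irreducible. As $\CC$ is uncountable, one of them is all of $\Spec Z$. So $Pf$ is a finite sum. Passing to $H$, we get $H\subseteq\mathcal B\subseteq P^{-1}H$. Since $W$ is projective, $\cL_\fs=\mathcal BW\subseteq V$.

\emph{Step 3: an upper bound.} For $k=1,2$, define
\[
Y_k^L=\{y\in P^{-1}Y_k:\ y|_\la\in L_\la\cdot(A^{\otimes k}\otimes_Z R_\la)\text{ for all }\la\},
\]
and filter it in the same way as $Y_k$. Claims~\ref{claim:delta} and~\ref{claim:graded} and the coprimality above give
\begin{equation}\label{eq:L_graded}
\gr_\la Y_k^L\subseteq L_\la\epsilon_\la\Delta_\la^{\otimes k}.
\end{equation}

For $f\in\mathcal B$, the operator $L_\la^{-1}f$ preserves $\Delta_\la$. Otherwise, it has a pole along a component of the divisor of $P|_\la$. At a general point $z$ of this component no two segments are linked, so $\Delta_\la(z)=\pi_z$. The pole persists on the curve of unramified twists of $z$, which contradicts the facts recalled in Step~2.

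The coordinates of $f|_\la$ are the functions $\langle fw,w'\rangle|_\la$ with $w,w'\in W$, and $w|_\la\in\Delta_\la$. We conclude that $\mathcal B\subseteq Y_2^L$ and $\cL_\fs\subseteq Y_1^L$.

\emph{Step 4: equality.} The space $e_\la\mathcal Be_\la$ acts on $v_\la$ by scalars. By Claim~\ref{claim:delta} and Step~3, these scalars form $L_\la\mathfrak b$ for an ideal $\mathfrak b\subseteq R_\la$.

Fix $z$, and put $\pi=\pi_z$. The operator $\pi(e_\la)$ has rank one, since $v_\la$ generates $\Delta_\la$. So along the curve of twists of $z$, the scalar attached to $e_\la fe_\la$ is the trace of $\pi_t(e_\la fe_\la)$. The values at $t=1$ of the operators $L(\pi_t)^{-1}\pi_t(f)$ form a non-zero sub-bimodule of $\End_\CC(\pi)$. They therefore include $\pi(e_\la)$, and so $\mathfrak b$ does not vanish at $z$.

Hence $\mathfrak b=R_\la$, and there is $b_\la\in\mathcal B$ with $b_\la v_\la=L_\la v_\la$. By \eqref{eq:leading}, the elements $b_\la y_{1,\la}\in\cL_\fs$ and $b_\la y_{2,\la}\in\mathcal B$ lie in $\cF_\la$, and their restrictions generate the right side of \eqref{eq:L_graded}. So \eqref{eq:L_graded} is an equality, $\cL_\fs=Y_1^L$, and $\mathcal B=Y_2^L$.

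Contraction gives a filtered map $Y_3\otimes_H Y_1^L\to Y_2^L$. The image of $y_{3,\la}\otimes b_\la y_{1,\la}$ restricts to $\kappa_\la L_\la\epsilon_\la v_\la^{\otimes2}$. So we have surjections
\[
\Delta_\la^{\otimes2}\twoheadrightarrow Y_3\otimes_H\gr_\la Y_1^L\twoheadrightarrow\gr_\la Y_2^L\cong\Delta_\la^{\otimes2}.
\]
As in the proof of Theorem~\ref{thm:gluing}, the map is bijective. This is the required isomorphism of bimodules $Y(2)\otimes_G\cL\cong S(\M_n(F))$.
\end{proof}

\subsection{The Case of \texorpdfstring{$\GL(2)$}{GL(2)}}

Let $n=2$ and $\operatorname{char}F\neq2$. Let $Y'=S(\M_2(F)\times F^\times)$ be the $G^3$-module of \cite{Dor20}, and let $\circledast$ be the product it defines. We use three facts from \cite[\S\S2.3, 3.3, 3.5]{Dor20}. The three actions of the Bernstein center on $Y'$ agree. Applying $\Phi$ to any one action gives $S(G)$. The module $\cInd_{\SL_2(\cO_F)}^G\CC$ is isomorphic to its own square.

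\begin{proposition}
We have $Y'\cong Y(2)$, and the symmetric monoidal structures $\circledast$ and $\star$ are isomorphic.
\end{proposition}
\begin{proof}
Fix a block, and use \eqref{eq:intersection} for $G$-modules. Applying $\Phi$ to all three actions on $Y'_\fs$ gives $\Phi(W)\cong Z$. So elements of $Y'_\fs$ define trilinear forms on $W$, and we get a map $j\colon Y'_\fs\to E^{\otimes3}$.

Applying $\Phi$ to one action turns $j$ into a bimodule map $S(G)_\fs\to E^{\otimes2}$. This is a $K$-multiple of the inclusion of $Y_2$. The multiplier is a unit of $Z$, since the map becomes bijective when $\Phi$ is applied twice more. Thus contracting any factor of $j(y)$ with an element of $W$ gives an element of $Y_2$. It follows that $j(Y'_\fs)\subseteq Y_3$. The resulting map $M\circledast N\to M\star N$ is bijective when $M$ or $N$ is $W$, and is always bijective after applying $\Phi$.

If $H$ is commutative, then $W$ generates the block, and $j$ is bijective. Otherwise $H=H_2(q)\cong W\oplus E$, and $E$ is the component of $\cInd_{\SL_2(\cO_F)}^G\CC$ in the block. So $E\circledast E\cong E$. Since $E=\Delta_{(1,1)}$, Claim~\ref{claim:orthogonal} shows that $E\star E$ is a quotient of $E$. Its generic fiber is $V$, so $E\star E\cong E$. The comparison map is then an element of $\End_H(E)=Z$, and it is a unit because it is bijective after applying $\Phi$. So $j$ is bijective in this case too.

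Rescale $j$ by a unit, so that it respects the identifications of $W\circledast W$ and $W\star W$ with $W$. Compatibility with the other constraints can be checked on projective objects. Their products are torsion-free over $Z$, so we may extend scalars to $K$. There, every object is a direct sum of copies of the unit, and the constraints are forced.
\end{proof}

\part{Abstractly Automorphic Representations}\label{part:global}

\section{Global Automorphic Forms}

\subsection{Introduction}

Let $F$ be a global function field and $G=\GL_n(\bA)$. This section proves Theorem~\ref{thm:intro_global}. We first assemble the local products, then describe the $\cI$-modules by an ideal of $S(G)$, and finally compare them with automorphic forms.

\subsection{Global Symmetric Monoidal Structure}

Let $v$ be a place where $\psi_v$ is unramified and $\GL_n(\cO_v)$ has volume one. Let $w_v\in\one_v$ be the spherical function supported on $U(F_v)\GL_n(\cO_v)$ with $w_v(1)=1$. By Shintani's formula \cite{Shi76}, the spherical vectors of $\one_v$ form a free module on $w_v$ over the center $Z$ of the unramified block.

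Let $y_v(k)$ be the $\GL_n(\cO_v)^{k+1}$-invariant multilinear map sending $(w_v,\dots,w_v)$ to $w_v$. Filling all but one of its inputs with elements of $W$ gives a $Z$-multiple of the spherical idempotent. Hence $y_v(k)\in Y_v(k)$. These vectors are $\fS_{k+1}$-invariant, and substituting $y_v(l)$ into $y_v(k)$ gives $y_v(k+l-1)$.

\begin{construction}
Let $Y(k)$ be the restricted tensor product of the $Y_v(k)$ with respect to the vectors $y_v(k)$. Put $M\star N=Y(2)\otimes_{G\times G}(M\otimes N)$.
\end{construction}

We have $Y(0)=\one$ and $Y(1)=S(G)$. Tensor products commute with filtered colimits of rings and modules, so Theorem~\ref{thm:gluing} holds for these spaces. As in Corollary~\ref{cor:monoidal}, $\star$ is a symmetric monoidal structure on $\Mod(G)$.

\subsection{The Algebra of Poincar\'e Series}

Let $J$ be the kernel of \eqref{eq:poincare}, so that $\cI=\one/J$. As observed in \cite[\S3.6]{Dor20}, a quotient of the unit is automatically an algebra. Indeed, $J\star\one$ maps onto $J\star\cI$, so the map $J\star\cI\to\cI$ is zero. Hence $\cI\to\cI\star\cI$ is an isomorphism, and its inverse is a commutative and associative multiplication.

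In the same way, an object $M$ has at most one $\cI$-module structure, and every morphism respects it. It has one exactly when $J\star M\to M$ is zero. The image of this map is $\fa M$, where $\fa$ is the two-sided ideal
\[
\fa=\operatorname{span}\{y(w,\cdot): y\in Y(2),\ w\in J\}\subseteq Y(1)=S(G).
\]
So $\Mod^{\mathrm{aut}}(G)$ is the full subcategory of modules killed by $\fa$.

\begin{proof}[Proof of Item~1 of Theorem~\ref{thm:intro_global}]
Only contragredients need an argument. We must show that $\fa$ is stable under $g\mapsto g^{-1}$. Exchanging the output of $y\in Y(2)$ with its second input transposes $y(w,\cdot)$. So $\fa$ is stable under transposition.

Let $w_0$ be anti-diagonal with alternating signs. The automorphism $g\mapsto w_0g^{-T}w_0^{-1}$ preserves $U$, $\theta$, $\GL_n(F)$ and every $\GL_n(\cO_v)$. By transport of structure, it preserves $\fa$. Since $\fa$ is also stable under conjugation, we are done.
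\end{proof}

\subsection{Abstract Automorphicity}

The dual of \eqref{eq:poincare} takes a function in $\widetilde\cS$ to its Whittaker coefficient. It factors through $\widetilde\cI\subseteq\widetilde\one$, which is killed by $\fa$ by Item~1.

\begin{proof}[Proof of Item~2 of Theorem~\ref{thm:intro_global}]
Let $\sigma$ be a cuspidal automorphic representation of a Levi subgroup, and let $I(\sigma,s)$ be the family induced from its unramified twists. Take $s$ sufficiently positive. The Whittaker coefficient of the Eisenstein series then unfolds to a Jacquet integral. This is non-zero on $I(\sigma,s)$, since $\sigma$ is generic; see \cite[Chapter~7]{Sha10}.

If $s$ also avoids countably many hypersurfaces, then all local factors of $I(\sigma,s)$ are irreducible. In that case $I(\sigma,s)$ embeds in $\widetilde\cI$, and is killed by $\fa$. By analytic continuation, $\fa$ kills $I(\sigma,s)$ for all $s$.

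It follows that $\fa$ kills the pseudo-Eisenstein series attached to cuspidal data, since these are formed equivariantly from sections of the families $I(\sigma,s)$. They span a dense subspace of $L^2(\GL_n(F)\backslash G)$, by \cite[II.1.12]{MW95} and decomposition under the center. So $\fa$ kills $L^2$, and in particular $\cS$. Item~1 now gives the claim for $\widetilde\cS$.
\end{proof}

For the last item, we must produce an automorphic form from a representation that may not be generic. We do so using its square, which always has a Whittaker model.

\begin{proof}[Proof of Item~3 of Theorem~\ref{thm:intro_global}]
By Items~1 and~2, automorphic representations are killed by $\fa$. Conversely, let $\pi$ be irreducible and killed by $\fa$. By Schur's lemma, almost all spherical Hecke algebras act on its spherical vectors by characters. So $\pi$ is admissible, and $\pi=\bigotimes'_v\pi_v$.

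Regard smooth duals as right modules. Using the output and the second input of $Y(2)$, form
\[
N=\widetilde\pi\otimes_G Y(2)\otimes_G\pi=\textstyle\bigotimes'_v N_v.
\]
Define $\omega\colon N\to\widetilde\one$ by sending $\tilde\xi\otimes y\otimes\xi$ to the functional $w\mapsto\tilde\xi\big(y(w,\cdot)\xi\big)$. Since $\fa\pi=0$, the image of $\omega$ lies in $\widetilde\cI$.

By Theorems~\ref{thm:gluing}(3) and~\ref{thm:squares}, we have $N_v\cong M(\pi_v)^T$. The local map $\omega_v$ is non-zero, because the operators $y(w,\cdot)$ span the local Hecke algebra. As $\dim\Phi(M(\pi_v))=1$, the kernel of $\omega_v$ is degenerate, and hence zero.

For almost all $v$, the distinguished vector of $N_v$ takes the value $1$ on $w_v$. So $\omega$ is injective. This vector also spans the spherical line of the unramified principal series $N_v$, and so has non-zero image in the quotient $\pi_v^T\cong\widetilde\pi_v$. Therefore $N$ maps onto $\widetilde\pi$.

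Choose $\nu\in N\subseteq\widetilde\cI$ with non-zero image in $\widetilde\pi$. Let $C$ be a principal congruence subgroup fixing $\nu$. Let $u$ be a place prime to its level, with spherical Hecke algebra $Z_u$. Then $\nu$ is a functional on $\cI^C/\mathfrak m\cI^C$, for a maximal ideal $\mathfrak m\subseteq Z_u$.

The $Z_u$-module $\cS^C$ is finitely generated. Indeed, its co-invariants under a central uniformizer at $u$ are finitely generated by \cite[Proposition~1]{Xue20}. Since this uniformizer shifts the grading by $\deg\det$, homogeneous lifts of generators generate $\cS^C$.

By the Artin--Rees lemma, $\cI^C\cap\mathfrak m^p\cS^C\subseteq\mathfrak m\cI^C$ for some $p$. So $\nu$ extends to a functional $\phi$ on $\cS^C/\mathfrak m^p\cS^C$. This is a $Z_u$-finite function on $\GL_n(F)\backslash G/C$, and hence an automorphic form \cite[\S5]{BJ79}. The module generated by $\phi$ maps onto the module generated by $\nu$, and thus onto $\widetilde\pi$.

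We have shown that $\widetilde\pi$ is automorphic. By Item~1, the same argument applies with $\widetilde\pi$ in place of $\pi$. So $\pi$ is automorphic.
\end{proof}

\appendix

\section{Other Split Groups}\label{app:other}

\begin{proof}[Proof of Theorem~\ref{thm:intro_other}]
Suppose that all simple factors have type $A$. Let $\mathbf Z$ be the center, so that $\mathbf G$ is a quotient of $\prod\SL_{n_i}\times\mathbf Z$. As $\mathbf Z$ is a split torus, the map $\prod\mu_{n_i}\to\mathbf Z$ extends to $\prod\mathbb G_m$. Thus $\mathbf G$ is the quotient of $\prod\GL_{n_i}\times\mathbf Z$ by a split central torus. By Hilbert's Theorem~90, $\mathbf G(F)=G'/C$, where $G'$ is a product of general linear groups and $C$ is central.

Section~\ref{sect:product} applies to $G'$ without change. Elements of $C$ act through the Bernstein center. So $\Mod(G'/C)$ is closed under $\star$, and the co-invariants $\one_C$ are a unit for it. This is the Whittaker space of $G'/C$. The Bernstein variety of $G'/C$ is a closed subvariety of that of $G'$, so the product is bilinear over its center.

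Conversely, suppose that some simple factor is not of type $A$. Then $\mathbf G$ has a Levi subgroup $\mathbf L$ of type $B_2$, $D_4$ or $G_2$. Let $k$ be the residue field. The group $\mathbf L(k)$ has a cuspidal unipotent representation $\tau$. It is trivial on the center. It is not generic, since the only generic unipotent representation is the Steinberg representation. See \cite[Chapters~12--13]{Car85}.

Inflate $\tau$ to $\mathbf L(\cO_F)$, extend it trivially across the center of $\mathbf L(F)$, and induce with compact support. This gives an irreducible supercuspidal representation $\sigma$. By the Iwasawa decomposition, a Whittaker functional on $\sigma$ would give a non-zero functional on $\tau$, equivariant for a character of the maximal unipotent subgroup of $\mathbf L(k)$. This character is trivial on the non-simple root subgroups. It cannot be trivial on a simple root subgroup, as $\tau$ is cuspidal. It cannot be non-trivial on all of them, as $\tau$ is not generic. So $\sigma$ is not generic, and the same holds for its dual.

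By Rodier's heredity theorem \cite{Rod73}, the component of $\one$ in the block of $(\mathbf L,\sigma)$ has no irreducible quotient. It is finitely generated \cite{BH03}, so it vanishes. The idempotent of this block therefore kills $\one$. Given a product as in Item~1, bilinearity would force this idempotent to kill every $M\cong\one\star M$. This is a contradiction.
\end{proof}

\end{document}
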